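\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Dbar}{\overline{\Delta}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\title{A bounded thickening knows the Hodge numbers of its liftings}
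\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hodge numbers in degree \(n\) of a smooth proper scheme over a
\(p\)-adic ring of integers are determined by its reduction modulo an explicit
power of \(p\), which depends only on \(n\) and on the different. Both dependences
are needed. For every \(m\) we construct smooth projective \(\Z_p\)-schemes, and
also threefolds over a cyclotomic base, which agree modulo \(p^m\) and have
different Hodge numbers.
\end{abstract}

\maketitle

\section{Introduction}

How much of a smooth proper scheme over a \(p\)-adic ring must one see in order to
know the Hodge numbers of its generic fibre? Li \cite{Li18} showed, with
threefolds over ramified bases, that the special fibre is not enough. He asked
whether it can also fail to be enough over the Witt vectors. We show that a
thickening of the special fibre, of order bounded in advance, is always enough.
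We also show that this order has to grow with both the degree and the
ramification.

Let \(K\) be a complete discretely valued field of characteristic \(0\) with
perfect residue field \(\kappa\) of characteristic \(p\). Let \(\pi\) be a
uniformizer and normalize the valuation by \(v(\pi)=1\). Put \(e=v(p)\), and let
\(d\) be the valuation of the different of \(\cO_K\) over \(W(\kappa)\). Schemes over
\(\cO_K\) are written \(\mathcal X,\mathcal Y,\dots\), and their generic fibres
\(X,Y,\dots\). For \(n\ge1\) put
\[
 c(K,n)=nd+v(n!)+3\Big\lfloor \frac{en}{p-1}\Big\rfloor .
\]

\begin{theorem}\label{main}
Let \(\mathcal X\) and \(\mathcal Y\) be smooth proper \(\cO_K\)-schemes which become
isomorphic over \(\cO_K/\pi^{2c(K,n)+1}\). Then \(h^{i,j}(X)=h^{i,j}(Y)\) whenever
\(i+j\le n\). In particular, it suffices that they be isomorphic modulo \(p^M\) with
\[
 M\ \ge\ 2n\Big(\frac de+\frac4{p-1}\Big).
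\]
\end{theorem}

There is no hypothesis on \(p\), on the dimension, on torsion in cohomology, or on
the degeneration of a spectral sequence.

\begin{theorem}\label{unramified}
For every prime \(p\) and every \(m\ge1\) there are smooth projective
\(\Z_p\)-schemes \(\mathcal X,\mathcal Y\), with geometrically connected fibres,
which are isomorphic modulo \(p^m\) and satisfy \(h^{0,n}(X)\ne h^{0,n}(Y)\) for some
\(n\le p^{9m}\).
\end{theorem}

\begin{theorem}\label{threefolds}
For every prime \(p\) and every \(m\ge1\) there are smooth projective threefolds
\(\mathcal X,\mathcal Y\) over \(W(\Fbar)[\zeta_{p^{3m+1}}]\) which are isomorphic
modulo \(p^m\) and satisfy \(h^{2,0}(X)\ne h^{2,0}(Y)\).
\end{theorem}

Theorem~\ref{unramified} gives pairs as in Li's question, congruent to any
prescribed order. In Theorem~\ref{threefolds} we have \(d/e<3m+1\). So for fixed
\(n\ge2\), the linear dependence on the different in Theorem~\ref{main} is optimal
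up to a constant factor.

The earlier positive results known to us concern the special fibre and have
restrictive hypotheses. The work of Fontaine--Messing \cite{FM} and Kato covers
unramified liftings in small dimension. We recover the range \(e=1\), \(n\le p-2\),
where \(c(K,n)=0\). Li \cite{Li22} treats the case
\((\dim X+1)e<p-1\), assuming that \(\mathcal X\) lifts to the first order thickening
of \(\cO_K\) in the Breuil--Kisin prism. Yang \cite{Yang} bounds the Hodge polygon
of a lifting in terms of the special fibre, and determines it when the special
fibre satisfies conditions of Mazur--Ogus type. In another direction,
Hahn--Levy--Senger \cite{HLS} recover \'etale cohomology modulo \(p^r\) from a
thickening whose order grows with \(r\).

Theorem~\ref{main} is proved in Section~\ref{bound}. The invariant used there is
modelled on the virtual Hodge numbers of \cite{Li22}. It is controlled by the
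annihilator estimates of Li--Liu \cite{LL} (see also Gabber--Li \cite{GaL}) and by
the Sen operator of Drinfeld and Bhatt--Lurie \cite{BL}. Polynomials in this
operator were used to bound torsion for crystalline lattices in \cite{GL}. The
examples, in Sections~\ref{overZp} and~\ref{dimthree}, come from a pair of lattices
built in Section~\ref{lattices}. As in \cite{Li18} and \cite{Petrov}, a free
quotient turns the character of a finite group into a Hodge number.

\section{The bound}\label{bound}

Let \(\fS=W(\kappa)[[u]]\), with \(\varphi(u)=u^p\), and let \(E\) be the Eisenstein
polynomial of \(\pi\). We view \(\cO_K\)-modules as \(\fS\)-modules through
\(u\mapsto\pi\). Let \(\mathcal X\) be smooth and proper over \(\cO_K\). Write \(\Delta\)
for the prismatic complex over \((\fS,E)\) of its \(p\)-adic completion, and put
\(\Dbar=\Delta\otimes^L_\fS\cO_K\) and \(M^n=H^n(\Delta)\). Here and below \(H^n\)
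denotes hypercohomology. We use the following facts.

\begin{enumerate}
\item[(a)] The cohomology sheaves of \(\Dbar\) are
\(\mathcal H^j(\Dbar)\cong\Omega^j_{\mathcal X/\cO_K}\). The formation of \(\Delta\)
commutes with base change along maps of bounded prisms. The module \(M^n\) is
finitely generated, and there are maps \(\varphi^*M^n\to M^n\) and
\(M^n\to\varphi^*M^n\) whose two composites are \(E^n\) \cite[Theorem 1.8]{BS}.

\item[(b)] There is a canonical exact sequence
\[
 0\to M^n_\tor\to M^n\to M^n_{\mathrm{free}}\to \overline M{}^n\to0 .
\]
The first term is killed by a power of \(p\), the third is the double dual of
\(M^n\) and is free, and the last has finite length \cite[Proposition 4.3]{BMS}.

\item[(c)] The submodule \(T=M^{n+1}[u^\infty]\) satisfies
\(E^n\Ann(T)\subset\Ann(\varphi^*T)\) \cite[Proposition 3.1]{LL}.

\item[(d)] In the derived category of sheaves of \(\cO_K\)-modules, \(\Dbar\) has an
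endomorphism \(\Theta\) which acts on \(\mathcal H^j(\Dbar)\) as multiplication by
\(ja\). Here \(a=\pm E'(\pi)\), so that \(v(a)=d\). See \cite{BL} and \cite[\S2]{AHL}.
\end{enumerate}

Let us recall the origin of (d). The self-product of \((\fS,E)\) in the absolute
prismatic site of \(\cO_K\) is, modulo \(E\), the completed divided power algebra over
\(\cO_K\) on \(t=(u_1-u_2)/E(u_1)\) \cite[\S2]{GMW}. Base change along the two
structure maps gives an automorphism \(1+t\Theta\) of
\(\Dbar\otimes\cO_K[t]/(t^2)\). Canonically \(\mathcal H^j(\Dbar)\) is \(\Omega^j\)
twisted by the \((-j)\)-th power of \((E)/(E^2)\), and the ratio \(E(u_2)/E(u_1)\) maps
to \(1-E'(\pi)t\).

Fix \(n\ge 1\), and write \(M=M^n\) and \(c=c(K,n)\).

\begin{lemma}\label{annihilator}
There are \(g\in\Ann(T)\) and \(g'\in\Ann(\overline M)\) such that \(g(\pi)\) and
\(g'(\pi)\) have valuation at most \(\lfloor en/(p-1)\rfloor\).
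\end{lemma}

\begin{proof}
Let \(J\) be either annihilator. It contains a power of \(u\). Since \(\varphi\) is flat,
the two maps in (a) pass to \(\overline M\), and \(\varphi^*\) commutes with forming
annihilators. Together with (c), this gives \(E^nJ\subset\varphi(J)\fS\) in both cases.

Choose \(\pi_0=\pi\) and \(\pi_{j+1}^p=\pi_j\) in \(\overline K\). Let
\(\iota_j\colon\fS\to\cO_{\overline K}\) be \(\varphi^{-j}\) on \(W(\kappa)\) and send \(u\)
to \(\pi_j\). Then \(\iota_{j+1}\varphi=\iota_j\), and \(v(\iota_jE)=e/p^j\) for
\(j\ge1\). Let \(w_j\) be the least valuation of an element of \(\iota_j(J)\). Applying
\(\iota_{j+1}\) to the inclusion above gives
\[
 w_j\le en/p^{j+1}+w_{j+1}.
\]
As \(J\) contains a power of \(u\), we have \(w_j\to0\). Hence the integer \(w_0\) is at
most \(en/(p-1)\).
\end{proof}

Fix also \(-1\le i<n\). Put \(H=H^n(\Dbar)\) and \(Q=H^n(\tau^{>i}\Dbar)\), with the
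natural map \(\pr\colon H\to Q\). Put \(\varepsilon=n!\,a^n\).

\begin{lemma}\label{sen}
The rank of \(Q\) is \(h\coloneqq\sum_{j>i}h^{j,n-j}(X)\). There is an \(\cO_K\)-linear
map \(s\colon Q\to H\) with \(\pr\circ s=\varepsilon\).
\end{lemma}

\begin{proof}
The spectral sequence computing \(Q\) from the groups \(H^{n-j}(\Omega^j)\),
\(i<j\le n\), is \(\Theta\)-equivariant. Its rows have distinct eigenvalues, so it
degenerates after inverting \(p\). This gives the rank. Put
\[
 P_1(x)=\prod_{0\le j\le i}(x-ja),\qquad P_2(x)=\prod_{i<j\le n}(x-ja).
\]
The same spectral sequence shows that \(P_2(\Theta)\) kills \(Q\).

The endomorphism \(\Theta-ja\) of \(\tau^{\le j}\Dbar\) factors through
\(\tau^{\le j-1}\Dbar\). By induction \(P_1(\Theta)\) vanishes on \(\tau^{\le i}\Dbar\).
So \(P_1(\Theta)=s_0\circ\pr\) on \(\Dbar\), for some
\(s_0\colon\tau^{>i}\Dbar\to\Dbar\). There are no nonzero maps
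\((\tau^{\le i}\Dbar)[1]\to\tau^{>i}\Dbar\), and therefore \(\pr\circ s_0=P_1(\Theta)\).

Finally, partial fractions give
\[
 n!\,a^n=\sum_{j=0}^n(-1)^{n-j}\binom nj\prod_{0\le l\le n,\ l\ne j}(x-la).
\]
Each summand is divisible by \(P_1\) or by \(P_2\). So \(\varepsilon=A_1P_1+A_2P_2\) with
\(A_1,A_2\in\cO_K[x]\), and we take \(s=s_0\circ A_1(\Theta)\).
\end{proof}

We now make the following:

\begin{construction}\label{invariant}
The ideal \((u^m)\) is stable under \(\varphi\), and \((\fS/u^m,E)\) is a bounded prism
with \(\fS/(u^m,E)=\cO_K/\pi^m\). Let \(\Delta_m\) be the prismatic complex of
\(\mathcal X\otimes\cO_K/\pi^m\) over this prism, and let \(\Dbar_m\) be its reduction
modulo \(E\). Consider the natural map
\[
 \rho\colon\ G=H^n(\Delta_m)\longrightarrow B=H^n(\tau^{>i}\Dbar_m).
\]
With \(G_\tor\) the \(p\)-power torsion of \(G\), put
\[
 S=\rho(G)/\rho(G_\tor).
\]
This is an \(\cO_K/\pi^m\)-module which depends only on
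\(\mathcal X\otimes\cO_K/\pi^m\).
\end{construction}

\begin{proposition}\label{count}
If \(m>2c\), the minimal number of generators of \(\pi^cS\) is \(h\).
\end{proposition}

\begin{proof}
By (a), \(\Delta_m=\Delta\otimes^L\fS/u^m\). Since the \(\Omega^j\) are flat over
\(\cO_K\), we also have \(\tau^{>i}\Dbar_m=(\tau^{>i}\Dbar)\otimes^L\cO_K/\pi^m\). Thus
\(Q/\pi^m\) is a submodule of \(B\). The composite \(M\to G\to B\) is the reduction of the
natural map \(\alpha\colon M\to Q\).

For \(f\in\{E,u^m\}\) put \(H_f=H^n(\Delta\otimes^L\fS/f)\), so that \(H_E=H\) and
\(H_{u^m}=G\). There is an exact sequence
\[
 0\to M/f\to H_f\to M^{n+1}[f]\to0 .
\]
Take \(g,g'\) as in Lemma~\ref{annihilator}. We claim that
\begin{equation}\label{almost}
 gH_f\subset M/f,\qquad gg'(H_f)_\tor\subset\operatorname{im}(M_\tor\to H_f).
\end{equation}
By (b), \(M^{n+1}[f]\) is killed by a power of \(p\), hence by a power of \(u\). So it
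lies in \(T\), which proves the first inclusion. For the second, let
\(z\in(H_f)_\tor\) and represent \(gz\) by \(x\in M\). The module \(M_{\mathrm{free}}/f\)
has no \(p\)-torsion, so \(x\) maps to \(fy\) for some \(y\in M_{\mathrm{free}}\). Lift
\(g'y\) to \(y'\in M\). Then \(g'x-fy'\) lies in \(M_\tor\) and represents \(gg'z\).

Combining \eqref{almost} for \(f=E\) with Lemma~\ref{sen}, we get
\begin{equation}\label{almostQ}
 g\varepsilon\,Q\subset\alpha(M),\qquad
 gg'\varepsilon\,Q_\tor\subset\alpha(M_\tor).
\end{equation}
Put \(\lambda=g(\pi)^2g'(\pi)\varepsilon\), so that \(v(\lambda)\le c\). Recall that over
\(\cO_K\) the number of generators does not increase on passing to a subquotient.

Let \(Q'\) be the image of \(Q\) in \(B/\rho(G_\tor)\). By \eqref{almost} we have
\(gS\subset Q'\). By \eqref{almostQ}, the module \(gg'\varepsilon Q'\) is a quotient of
\(Q/Q_\tor\). Hence \(\lambda S\), and with it \(\pi^cS\), needs at most \(h\) generators.

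On the other hand, multiplication by \(gg'\) maps \(\rho(G)\) into \(Q/\pi^m\). By
\eqref{almost} it maps \(\rho(G_\tor)\) into the image of \(Q_\tor\). So it induces
\[
 \theta\colon S\longrightarrow (Q/Q_\tor)/\pi^m\cong(\cO_K/\pi^m)^h .
\]
The image of \(\theta\) contains the image of \(gg'\alpha(M)\), and hence that of
\(\lambda Q\) by \eqref{almostQ}. Therefore \(\theta(\pi^cS)\) contains
\(\pi^{2c}(\cO_K/\pi^m)^h\). As \(m>2c\), this module needs \(h\) generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{count}, the reduction modulo \(\pi^{2c+1}\) determines
\(\sum_{j>i}h^{j,n-j}(X)\) for every \(i\). So it determines the Hodge numbers in
degree \(n\). Lower positive degrees follow because \(c(K,n)\) increases with \(n\), and
degree \(0\) is determined by the special fibre. The last assertion follows from
\(v(n!)<en/(p-1)\).
\end{proof}

\section{Congruent lattices}\label{lattices}

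For the rest of the paper fix \(m\ge1\). Let \(\Phi_N\) be the \(N\)-th cyclotomic
polynomial, and put
\[
 q=p^{3m+1},\qquad k=p^{m-1},\qquad \Psi=\prod_{i=m+1}^{3m}\Phi_{p^i}.
\]
By Maranda's theorem \cite[Theorem 30.14]{CR}, a lattice over a group of order
\(p^N\) is determined by its reduction modulo \(p^{N+1}\). We need to know that a
precision linear in \(N\) is required even to determine its character. The matrices
below are of the kind that present Heller lattices, that is, syzygies of torsion
modules.

\begin{proposition}\label{pair}
There are modules \(V,V'\) over \(\Z_p[x]/(x^{q/p}-1)\), free over \(\Z_p\) of rank at
most \(p^{4m}\), such that
\begin{enumerate}
\item \(V/p^m\cong V'/p^m\) as \(\Z_p[x]\)-modules, and
\item the characteristic polynomial of \(x\) is \((x-1)^{(p-1)k}\Psi^{pk}\) on \(V\) and
\(\Phi_p^{k}\Psi^{pk}\) on \(V'\).
\end{enumerate}
\end{proposition}

\begin{proof}
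Let \((\psi,N)\) be either \((x-1,(p-1)k)\) or \((\Phi_p,k)\). Since
\(\Phi_p\equiv(x-1)^{p-1}\) modulo \(p\), the polynomial \(\psi^N\) modulo \(p^m\) is the
same in both cases.

Each of the \(2m\) factors of \(\Psi\) lies in the ideal \((p,\psi^N)\). So
\(\Psi\in(p^{2m},\psi^N)\). For \(0\le j<N\), Euclidean division then gives
\(\Psi=\psi^ja_j+p^{2m}b_j\) with \(a_j,b_j\in\Z_p[x]\). Consider
\[
 P_j=\begin{pmatrix}\psi^j&p^m\\-p^mb_j&a_j\end{pmatrix},\qquad
 P_j^+=\begin{pmatrix}\psi^{j+1}&p^m\psi\\-p^mb_j&a_j\end{pmatrix}.
\]
Their determinants are \(\Psi\) and \(\psi\Psi\), which are monic divisors of
\(x^{q/p}-1\). The cokernel of each matrix on \(\Z_p[x]^2\) is killed by the
determinant. It is free over \(\Z_p\), because the matrix is injective modulo \(p\).
The characteristic polynomial of \(x\) on it is the determinant.

Put \(U_\psi=\bigoplus_j\operatorname{coker}P_j\) and
\(U_\psi^+=\bigoplus_j\operatorname{coker}P_j^+\). Modulo \(p^m\) the matrices are
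diagonal, and the sums telescope:
\[
 U_\psi^+/p^m\cong U_\psi/p^m\oplus\Z_p[x]/(p^m,\psi^N).
\]
The last summand does not depend on the choice of \(\psi\). So we may take
\(V=U_{x-1}^+\oplus U_{\Phi_p}\) and \(V'=U_{x-1}\oplus U_{\Phi_p}^+\). Their rank is
\((p-1)k+p^m(p^{3m}-p^m)\le p^{4m}\).
\end{proof}

From now on \(\Gamma=\langle\gamma\rangle\) is cyclic of order \(q\), and
\(\overline\Gamma\) is its quotient of order \(q/p\). We regard \(V,V'\) as
\(\overline\Gamma\)-lattices, with \(\gamma\) acting as \(x\).

We will also use the Godeaux--Serre construction \cite[\S20]{Serre}. For every \(N\)
there is a smooth complete intersection \(\mathcal T\) of relative dimension \(N\) over
\(W(\F)\), for some finite field \(\F\), on which \(\Gamma\) acts freely. It is cut out by
general invariant forms in the projective space of a large multiple of the regular
representation.

\section{Examples over \(\Z_p\)}\label{overZp}

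We want a smooth \(\Gamma\)-scheme whose coherent cohomology sees \(V\). Its action
must have fixed points, where the usual Bertini theorem does not apply. The
construction is arranged so that enough equivariant equations survive at those
points.

Let \(R=\Z_p\times_{\Z/p^m}\Z_p\). This is a local ring, and its two projections to
\(\Z_p\) agree modulo \(p^m\). By Proposition~\ref{pair}, \(V\) and \(V'\) are the two
specializations of an \(R[\overline\Gamma]\)-module \(\mathcal V\) that is free over \(R\).

\begin{construction}\label{zerolocus}
Put \(r=\rk V+q\), and let \(0\le j<q\) be an integer, to be chosen later. Every
\(R\)-free \(R[\overline\Gamma]\)-module \(\mathcal N\) embeds in
\(R[\overline\Gamma]\otimes\mathcal N\) by
\(y\mapsto\sum_\sigma \sigma\otimes\sigma^{-1}y\), with \(R\)-free cokernel. So there is an
equivariant embedding \(\mathcal V\oplus R^j\subset R[\overline\Gamma]^r\) with \(R\)-free
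cokernel, where \(\Gamma\) acts trivially on \(R^j\). Let \(U_1\subset R[\Gamma]^r\) be the
preimage of this submodule. Put
\begin{gather*}
 C=\ker\big(R[\Gamma]\to R[\overline\Gamma]\big)\cong R[x]/\Phi_q,\qquad
 U=U_1\oplus C,\\
 H=R[\Gamma]^{r+2},\qquad \mathcal P=\mathbb P(C)\times\mathbb P(H),
\end{gather*}
where \(\mathbb P\) parametrizes lines. Thus
\(C^{r+1}\subset U\subset R[\Gamma]^{r+1}\), with \(R\)-free quotients, and
\(U/C^{r+1}=\mathcal V\oplus R^j\).

Put \(a=2q^2\) and \(b=2q^2+q\). We consider zero schemes
\(\mathcal Z\subset\mathcal P\) of \(\Gamma\)-equivariant polynomial maps
\(s\colon C\times H\to U\) of bidegree \((a+1,b)\).
\end{construction}

\begin{proposition}\label{bertini}
For some finite field \(\F\), there is such a map \(s\) over \(R\otimes W(\F)\) whose zero
scheme \(\mathcal Z\) is smooth of codimension \(\rk U\).
\end{proposition}

\begin{proof}
All polynomials in this proof have coefficients in \(R\otimes W(\Fbar)\). Their values
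and differentials are taken after reduction to \(\Fbar\), and a subscript \(0\) denotes
this reduction. Let \(\Sigma\) be the \(\Fbar\)-space of reductions of equivariant maps
of bidegree \((a+1,b)\). Invariants commute with flat base change, so every element of
\(\Sigma\) lifts to an equivariant map over some \(R\otimes W(\F)\). It is therefore
enough to show that a general element of \(\Sigma\) has surjective differential at
each of its zeros.

Let \(\mathbf x=([y_0],[z_0])\) be a point of \(\mathcal P_0\) with stabilizer
\(\Gamma'\). Since \(\Gamma'\) is a \(p\)-group, it fixes the vectors \(y_0\) and \(z_0\).

\emph{Step 1: it is enough to write down \(\Gamma'\)-equivariant maps of bidegree
\((1,q)\).} Choose a form \(t\) of bidegree \((q,q)\) which is nonzero at \(\mathbf x\) and
vanishes at the other points of its orbit. Put
\(\tau=(\prod_{\sigma\in\Gamma'}\sigma t)^{2q/|\Gamma'|}\). If \(s\) is
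\(\Gamma'\)-equivariant of bidegree \((1,q)\), then
\(\sum_{\sigma\in\Gamma/\Gamma'}\sigma(\tau s)\) is \(\Gamma\)-equivariant of bidegree
\((a+1,b)\). It has the same \(1\)-jet at \(\mathbf x\) as \(\tau s\), and
\(\tau(\mathbf x)\ne0\).

If \(\Gamma'=1\), all \(1\)-jets at \(\mathbf x\) arise in this way. The usual dimension
count then handles the free locus. From now on suppose that \(\Gamma'\neq1\). Choose a
generator \(\gamma'\) of \(\Gamma'\), and put \(\nu=[\Gamma:\Gamma']\).

\emph{Step 2: dimensions.} The module \(C\) is free of rank \(\nu\) over
\(R[\gamma']/\Phi_{|\Gamma'|}(\gamma')\), and \(H\) is free of rank \((r+2)\nu\) over
\(R[\Gamma']\). So the fixed locus of \(\Gamma'\) in \(\mathcal P_0\) has dimension
\[
 (\nu-1)+((r+2)\nu-1).
\]
Moreover
\[
 \Fbar[\Gamma]^{\Gamma'}=(\gamma'-1)^{|\Gamma'|-1}\Fbar[\Gamma]
 \ \subset\ (\gamma'-1)^{|\Gamma'|/p}\Fbar[\Gamma]=C_0 .
\]
Hence \(U_0^{\Gamma'}=(C_0^{\Gamma'})^{r+1}\), which has dimension \(w=(r+1)\nu\). As
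\(\Gamma'\) is cyclic, the space of \(\Gamma'\)-invariant linear forms on \(U_0\) has
dimension \(w\) as well.

Suppose that \(s\in\Sigma\) vanishes at \(\mathbf x\) and that \(ds\) is not surjective
there. The image of \(ds\) is \(\Gamma'\)-stable, so \(\xi\circ ds=0\) for some nonzero
\(\Gamma'\)-invariant form \(\xi\) on \(U_0\). We fix \((\mathbf x,\xi)\) and count the linear
conditions that \(s(\mathbf x)=0\) and \(\xi\circ ds=0\) impose on \(\Sigma\).

\emph{Step 3: three families of maps.} Write
\(y_0=(\gamma'-1)^{f-1}y_1\), where \(f=\deg\Phi_{|\Gamma'|}\) and \(y_1\) belongs to a basis
of \(C_0\) over \(\Fbar[\gamma']/(\gamma'-1)^f\). Let \(F(z)\) be a \(\Gamma\)-invariant form of
degree \(q\) with \(F(z_0)\neq0\), for instance the product of the translates of a
general linear form.

(i) The maps \(F(z)\phi(y)\), with \(\phi\in\Hom_{\Gamma'}(C,C^{r+1})\), take every value
in \(U_0^{\Gamma'}\) at \(\mathbf x\), because \(\phi(y_1)\) is arbitrary. So
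\(s(\mathbf x)=0\) imposes \(w\) conditions.

(ii) Choose \(\mathbf u\in U\) with \(\xi(\mathbf u)=1\), and a form \(\eta\) of bidegree
\((1,q-1)\) with \(\eta(\mathbf x)\ne0\). For a linear form \(\ell\) on \(H\) with
\(\ell(z_0)=0\), put
\[
 s=\sum_{\sigma\in\Gamma'}\sigma\big(\ell(z)\,\eta(y,z)\,\mathbf u\big).
\]
Then \(s(\mathbf x)=0\) and \(\xi\circ ds=\eta(\mathbf x)\sum_\sigma\sigma\ell\). The operator
\(\sum_\sigma\sigma\) has rank \((r+2)\nu\) on \(H_0^*\). So we obtain at least \((r+2)\nu-1\)
independent cotangent vectors along \(\mathbb P(H)\).

(iii) Suppose that \(\xi\) is nonzero on the last summand \(C_0\) of \(U_0\). In (i), take
\(\phi\) with values in this summand and with \(\phi(y_1)=0\). Then \(s(\mathbf x)=0\), and
\(\xi\circ ds\) runs through a \((\nu-1)\)-dimensional space of cotangent vectors along
\(\mathbb P(C)\).

\emph{Step 4: the count.} The pairs \((\mathbf x,[\xi])\) as in (iii) form a family of
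dimension at most \(w+(r+2)\nu+\nu-3\). Each imposes at least \(w+(r+2)\nu+\nu-2\)
conditions.

For the remaining pairs, \([\xi]\) lies in a projective space of dimension
\(w-\nu-1\). These pairs form a family of dimension at most \(w+(r+2)\nu-3\). By (i) and
(ii), each imposes at least \(w+(r+2)\nu-1\) conditions.

In both cases the number of conditions exceeds the dimension of the family. As there
are finitely many subgroups \(\Gamma'\), the proposition follows.
\end{proof}

The relative dimension of \(\mathcal Z\) is
\[
 n=2q-2+rq/p-\rk V-j .
\]
Since \(\rk V+j<r\le 2p^{4m}\), we have \(2\le n\le p^{9m}\). Let \(Z\) and \(Z'\) be the
generic fibres of the two specializations of \(\mathcal Z\) to \(W(\F)\). Both are complete
intersections of ample divisors in a product of projective spaces. By the Koszul
complex they are geometrically connected, and \(H^l(\cO)=0\) for \(0<l<n\).

\begin{proposition}\label{trace}
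For a suitable \(j\), the traces of \(\gamma\) on \(H^n(Z,\cO)\) and \(H^n(Z',\cO)\) are
different.
\end{proposition}

\begin{proof}
We compute the trace of \(\gamma\) on the Euler characteristic \(\chi(Z,\cO)\). Let \(\zeta\)
run through the primitive \(q\)-th roots of unity. For every \(l\in\Z\) we have
\begin{align*}
 \operatorname{tr}\big(\gamma\mid\chi(\mathbb P(C),\cO(l))\big)
   &=\sum_\zeta\frac{\zeta^{-l}}{-\zeta\Phi_q'(\zeta)},\\
 \operatorname{tr}\big(\gamma\mid\chi(\mathbb P(H),\cO(lq))\big)
   &=\binom{l+r+1}{r+1}.
\end{align*}
For \(l\ge0\) these are read off from the generating series \(1/\Phi_q(x)\) and
\((1-x^q)^{-r-2}\). They extend to all \(l\) by Serre duality. Next,
\[
 D(x)\coloneqq\det(1-x\gamma\mid U^*)=\Phi_q(x)^{r+1}(1-x)^jP(x),
\]
where \(P=(1-x)^{(p-1)k}\Psi^{pk}\). For \(Z'\), one replaces \(P\) by
\(\widetilde P=\Phi_p^k\Psi^{pk}\).

The Koszul complex of \(s\) has terms \(\bigwedge^lU^*\otimes\cO(-l(a+1),-lb)\), and \(q\)
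divides \(a\) and \(b\). Put \(\beta(l)=\binom{r+1-lb/q}{r+1}\). Then the trace of \(\gamma\) on
\(\chi(Z,\cO)\) is
\[
 \sum_\zeta\frac{1}{-\zeta\Phi_q'(\zeta)}
   \Big[\beta\Big(x\frac{d}{dx}\Big)D\Big](\zeta).
\]
The polynomial \(\beta\) has degree \(r+1\), and \(D\) vanishes to order \(r+1\) at \(\zeta\). So
only the leading term of \(\beta\) contributes, and the trace equals
\[
 -(-b/q)^{r+1}\operatorname{Tr}_{\Q(\zeta)/\Q}
   \Big((\zeta\Phi_q'(\zeta))^r(1-\zeta)^jP(\zeta)\Big).
\]
Now \(P(\zeta)\ne\widetilde P(\zeta)\). Indeed \(\Psi(\zeta)\ne0\), and for \(\zeta=e^{2\pi i/q}\)
we have \(|1-\zeta|<1<|\Phi_p(\zeta)|\) because \(q\ge16\). The elements \((1-\zeta)^j\),
\(0\le j<q\), span \(\Q(\zeta)\), and the trace form is nondegenerate. So the two traces
differ for some \(j\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unramified}]
Take \(j\) as in Proposition~\ref{trace}. The characters of \(H^n(Z,\cO)\) and
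\(H^n(Z',\cO)\) take values in \(\Q(\zeta_q)\) and in an unramified extension of \(\Q_p\).
Hence they are rational. A rational character of a cyclic group is determined by the
dimensions of the invariants of its subgroups. So for some \(\Gamma'\subset\Gamma\),
\[
 \dim H^n(Z,\cO)^{\Gamma'}\ne\dim H^n(Z',\cO)^{\Gamma'} .
\]

Enlarging \(\F\), choose \(\mathcal T\) as in Section~\ref{lattices}, of relative dimension
\(n+1\). The group \(\Gamma'\) acts freely on \(\mathcal Z\times\mathcal T\). So the quotient is
smooth and projective over \(R\otimes W(\F)\), and its formation commutes with base change.
Its two specializations to \(W(\F)\) agree modulo \(p^m\). By the K\"unneth formula their
generic fibres have \(h^{0,l}=0\) for \(0<l<n\), while their \(h^{0,n}\) are the two
dimensions above.

Let \(\mathcal X,\mathcal Y\) be their Weil restrictions along the finite \'etale map
\(\Z_p\to W(\F)\). These are smooth and projective, and they agree modulo \(p^m\).
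Geometrically each is a product of \([\F:\F_p]\) conjugates, so both values of \(h^{0,n}\)
get multiplied by \([\F:\F_p]\).
\end{proof}

\section{Examples in dimension three}\label{dimthree}

Let \(\cO=W(\Fbar)[\zeta]\), with \(\zeta\) a primitive \(q\)-th root of unity and with
uniformizer \(\pi\). Put \(\Lambda=\cO[x]/\Phi_q\). Let \(L\) and \(L'\) be \(V\otimes\cO\) and
\(V'\otimes\cO\), with \(x\) acting as \(\zeta\gamma\). This operator is semisimple after
inverting \(p\), and its eigenvalues are primitive \(q\)-th roots of unity. So \(L\) and
\(L'\) are \(\Lambda\)-lattices, and \(L/p^m\cong L'/p^m\).

\begin{proposition}\label{abelian}
There are polarized abelian schemes \(\mathcal A,\mathcal A'\) over \(\cO\), with actions of
\(\Gamma\), such that
\begin{enumerate}
\item they are isomorphic modulo \(p^m\), compatibly with the polarizations and the
actions, and
\item \(H^0(A,\Omega^1)\) and \(H^0(A',\Omega^1)\) have different characters.
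\end{enumerate}
\end{proposition}

\begin{proof}
Let \(F\) be an imaginary quadratic field in which \(p=\mathfrak p\bar{\mathfrak p}\) splits.
Put \(D=\cO_F[x]/\Phi_q\), the ring of integers of the CM field \(F(\zeta_q)\). We consider
abelian schemes with an action of \(D\) and a polarization of degree prime to \(p\), whose
Rosati involution induces complex conjugation on \(D\). The group \(\Gamma\) acts through
\(\gamma\mapsto x\).

The \(p\)-divisible group of such an abelian scheme is \(G\times G^\vee\), where \(G\) is the
\(\mathfrak p\)-part. By the Serre--Tate theorem, deforming the abelian scheme with all its
structure is the same as deforming \(G\) with its action of \(\Z_p[x]/\Phi_q\). Write
\(\omega_G\subset\mathbb D(G)\) for the Hodge filtration.

\emph{The special fibre.} Over \(\Fbar\), the Dieudonn\'e module of \(G\) is torsion-free over
the discrete valuation ring \(W(\Fbar)[x]/\Phi_q\). So its reduction is free over
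\(\Lambda/\pi=\Fbar[x]/(x-1)^{q-q/p}\).

For \(0\le l\le q-q/p\), choose a CM type of \(F(\zeta_q)\) with exactly \(l\) embeddings above
\(\mathfrak p\), and a Riemann form for it. Choose a fractional ideal whose
\(\bar{\mathfrak p}\)-part is dual to its \(\mathfrak p\)-part for this form. We get a CM
abelian variety of the above kind, and it has potentially good reduction. For its
reduction, \(\omega_G\) is an \(l\)-dimensional submodule of \(\Lambda/\pi\), hence is
isomorphic to \(\Fbar[x]/(x-1)^l\). Every finite \(\Lambda/\pi\)-module is a sum of such
modules. Taking a product, we find \(\mathcal A_0\) over \(\Fbar\) with \(\omega_G\cong L/\pi\).

\emph{Lifting.} Let \(N\) be any \(\Lambda\)-lattice. Suppose that \(G_l\) is a deformation of
\(G\) over \(\cO/\pi^l\), with its action and with a \(\Lambda\)-linear isomorphism
\(N/\pi^l\cong\omega_{G_l}\). We claim that these data lift to \(\cO/\pi^{l+1}\).

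Give the square-zero ideal \(\pi^l\cO/\pi^{l+1}\) the trivial divided powers, which are
nilpotent. The value \(\mathbb D\) of the crystal of \(G_l\) on \(\cO/\pi^{l+1}\) is free over
\(\cO/\pi^{l+1}\), and its reduction is free over \(\Lambda/\pi\). So it is free over
\(\Lambda/\pi^{l+1}\). Since \(\Lambda\) is monogenic, \(\Lambda\cong\Hom_\cO(\Lambda,\cO)\), and
therefore
\[
 \Hom_\Lambda(N,\Lambda/\pi^l)\cong\Hom_\cO(N,\cO/\pi^l)
\]
compatibly in \(l\). Thus \(N/\pi^l\to\mathbb D/\pi^l\) lifts to a \(\Lambda\)-linear map
\(N/\pi^{l+1}\to\mathbb D\). This map is injective modulo \(\pi\), so it is an isomorphism
onto an \(\cO/\pi^{l+1}\)-direct summand. The claim follows from the
Grothendieck--Messing theorem \cite[V.1.6]{Messing}.

Apply the claim with \(N=L\) until \(\cO/p^m\) is reached. Then continue once with \(L\) and
once with \(L'\). The two polarized formal abelian schemes so obtained are algebraizable,
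and they satisfy (1).

\emph{The characters.} In \(H^1_{\mathrm{dR}}\), the polarization identifies the
\(\bar{\mathfrak p}\)-part of the Hodge filtration with the annihilator of \(\omega_G\). So as
representations of \(\Gamma\),
\[
 H^0(A,\Omega^1)=\big(L\oplus(\mathbb D(G)/L)^*\big)[1/p].
\]
The modules \(\mathbb D(G)\) for \(\mathcal A\) and \(\mathcal A'\) are free over \(\Lambda\) of the
same rank. Hence the two characters in (2) differ by \(\delta-\delta^*\), where
\[
 \delta=[L]-[L']=(p-1)k\,[\zeta]-k\sum_{\eta^p=1,\ \eta\ne1}[\zeta\eta].
\]
Here \([\zeta]\) is the character \(\gamma\mapsto\zeta\). The cosets \(\zeta\mu_p\) and
\(\zeta^{-1}\mu_p\) are disjoint, so \(\delta\neq\delta^*\).
\end{proof}

\begin{construction}
Choose \(\mathcal T\) as in Section~\ref{lattices}, of relative dimension \(3\), and base
change it to \(\cO\). For \(\mathcal A_1,\mathcal A_2\in\{\mathcal A,\mathcal A'\}\) put
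\[
 \mathcal W(\mathcal A_1,\mathcal A_2)
 =(\mathcal A_1\times\mathcal A_2\times\mathcal T)/\langle(\gamma,\gamma^{-1},\gamma)\rangle .
\]
\end{construction}

\begin{proof}[Proof of Theorem~\ref{threefolds}]
The actions are free, so these schemes are smooth and projective. They are all isomorphic
modulo \(p^m\). The polarizations give compatible ample line bundles on the products, and
their norms give compatible ample line bundles on the quotients.

Write \(\omega_i=H^0(A_i,\Omega^1)\), with character \(\chi_i\). Let \(h(A_1,A_2)\) be the number
\(h^{2,0}\) of the generic fibre of \(\mathcal W(\mathcal A_1,\mathcal A_2)\). As
\(h^{1,0}(T)=h^{2,0}(T)=0\), we have
\[
 h(A_1,A_2)=\dim\big(\textstyle\bigwedge^2\omega_1\big)^\Gamma
   +\dim\big(\textstyle\bigwedge^2\omega_2\big)^\Gamma+\langle\chi_1,\chi_2\rangle .
\]
If \(\chi,\chi'\) are the characters for \(A,A'\), it follows that
\[
 h(A,A)+h(A',A')-2h(A,A')=\langle\chi-\chi',\chi-\chi'\rangle>0 .
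\]
So two of the three schemes have different \(h^{2,0}\).

Take a high power of the ample line bundle, so that it is very ample and its \(H^1\)
vanishes on both schemes. By Bertini's theorem, choose sections on the common special
fibre which cut out a smooth threefold. Lift them modulo \(p^m\), and then to each of the
two schemes. The resulting smooth threefolds agree modulo \(p^m\). By the Lefschetz
hyperplane theorem, cutting has not changed \(h^{2,0}\).
\end{proof}

\section{Complements and Remarks}

\subsection{Formal and non-liftable schemes}
The proof of Theorem~\ref{main} applies unchanged to smooth proper formal schemes and
their rigid generic fibres. Moreover, Construction~\ref{invariant} makes sense for any
smooth proper scheme over \(\cO_K/\pi^m\). So when \(m>2c(K,n)\) it attaches to such a scheme
numbers which equal the Hodge numbers in degree \(n\) of every lifting.

\subsection{Final Remarks}
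Let \(\mu(K,n)\) be the least \(M\ge1\) such that the reduction modulo \(p^M\) determines the
Hodge numbers in degrees at most \(n\), for all smooth proper \(\cO_K\)-schemes. Put
\(K_N=W(\Fbar)[1/p](\zeta_{p^N})\), for which \(d/e=N-1/(p-1)\). Our three theorems give, for
\(N\ge1\) and \(n\ge2\),
\[
 \frac N3\le\mu(K_N,n)\le2n(N+3),\qquad
 \frac{\log_pn}{9}<\mu(\Q_p,n)\le\Big\lceil\frac{8n}{p-1}\Big\rceil .
\]
The first pair of inequalities settles the order of growth along the cyclotomic tower.
The dimension in Theorem~\ref{threefolds} is also the least possible, since for curves and
surfaces the special fibre already suffices \cite{Li18}.

We have not determined the order of growth in the degree. By Maranda's theorem, two
lattices with different characters that agree modulo \(p^m\) require a group of order at
least \(p^m\). This is why the degree in Theorem~\ref{unramified} is exponential in \(m\).

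\begin{question}
Is \(\mu(\Q_p,n)\) logarithmic in \(n\), linear in \(n\), or in between? What is the least \(n\)
for which \(\mu(\Q_p,n)>1\)?
\end{question}

\end{document}
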